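\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\BdR}{B^+_{\mathrm{dR}}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\td}{tr.deg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
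\newtheorem{question}[subsection]{Question}

\begin{document}

\title{Manin--Mumford for $p$-adic analytic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a subvariety of a geometrically simple abelian variety $A$ with good reduction over a finite extension of $\mbb{Q}_p$, and let $W$ be a subspace of $\Lie A$ with $\dim X+\dim W<\dim A$. We prove that only finitely many points of $X$ over $\overline{\mbb{Q}}_p$ have their $p$-adic logarithm in $W$. This joins the finiteness theorems of Raynaud and Chabauty, in every dimension and without a bound on the field of definition. When $A$ is not simple, we prove finiteness away from any $p$-adic tube around an explicit closed anomalous locus. The main step is a form of Brody's reparametrization on the Fargues--Fontaine curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and earlier work}

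Fix a finite extension $K/\mbb{Q}_p$ with uniformizer $\pi$ and residue field $\mbb{F}_q$. We write $\Kb$ for an algebraic closure, $C$ for its completion, $k$ for its residue field, and $v$ for the valuation with $v(\pi)=1$. Let $A/\mc{O}_K$ be an abelian scheme of relative dimension $g$. Its logarithm $A(\Kb)\to\Lie A_{\Kb}$ is surjective, and the kernel is the torsion subgroup. Given a subspace $W\subseteq\Lie A_{\Kb}$, we set $\fq=\Lie A_{\Kb}/W$. We use the letter $\lambda$ both for the projection to $\fq$ and for the resulting homomorphism
\[ \lambda\colon A(\Kb)\longrightarrow \fq .\]
The coordinates of $\lambda$ are $\dim\fq$ independent abelian integrals. Its kernel is the analytic subgroup $\log^{-1}(W)$, which has uncountable rank unless $W=0$.

Two classical theorems concern the fibres of $\lambda$ on a closed subvariety $X\subseteq A_{\Kb}$. Raynaud's theorem \cite{raynaud} treats all of $X(\Kb)$, but only for $W=0$. Chabauty's method \cite{chabauty,coleman:chabauty} allows $W\neq0$, but only sees the points over one finite extension of $K$. These form a compact set, so finiteness is a local question. Over $\Kb$ there are infinitely many residue discs, and $\lambda$ is unbounded on each. The problem we address is whether $\dim X+1$ integrals can still have infinitely many common zeros on $X(\Kb)$.

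There is a geometric source of such zeros. For an abelian subvariety $B\subseteq A_{\Kb}$, put $\rho(B)=\dim\lambda(\Lie B)$. On a translate of $B$, the equation $\lambda=c$ imposes only $\rho(B)$ conditions.

\begin{definition}
An irreducible closed subvariety $Y\subseteq X$ is \textsf{anomalous} if it lies in a translate of an abelian subvariety $B$ with $\dim Y\geq\max(1,\rho(B))$. We write $Z$ for the union of the anomalous subvarieties.
\end{definition}

For a closed subvariety $Z$ of the generic fibre, $\dist(x,Z)$ denotes the maximum of $|f(x)|$ as $f$ runs over local generators of the ideal of the closure of $Z$ in the abelian scheme. It is $1$ when $Z$ is empty. We prove

\begin{theorem}\label{theorem.main}
Let $X\subseteq A_{\Kb}$ be a closed subvariety and let $W\subseteq \Lie A_{\Kb}$ be any subspace.
\begin{enumerate}
\item The anomalous locus $Z$ is Zariski closed.
\item For every $c\in\fq$ and $\varepsilon>0$, the set
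\[\{x\in X(\Kb)\;:\;\lambda(x)=c,\ \dist(x,Z)\geq\varepsilon\}\]
is finite.
\end{enumerate}
In particular, if $X$ has no anomalous subvariety, then every fibre of $\lambda\colon X(\Kb)\to\fq$ is finite.
\end{theorem}

\begin{remark}\label{remark.statement}
A few comments on the hypotheses are in order.
\begin{enumerate}
\item Nothing is assumed about $p$, the ramification of $K$, the Newton polygon of $A$, or the singularities and reduction of $X$.
\item Suppose $\dim X+\dim W<g$, and suppose that $X$ meets every translate of every $B$ in dimension at most $\max(0,\dim X+\dim B-g)$. Then $Z$ is empty, because $\rho(B)\geq\dim B-\dim W$. The strict inequality is needed, as $X=A$ and $W=0$ show.
\item When $Z$ is not empty, we do not prove that $\varepsilon$ can be dispensed with. See \S\ref{s.questions}.
\end{enumerate}
\end{remark}

\begin{corollary}\label{corollary.simple}
Suppose $A_{\Kb}$ is simple.
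\begin{enumerate}
\item If $\dim X+\dim W<g$, then $X(\Kb)$ meets every coset of $\log^{-1}(W)$ in a finite set.
\item If $\Gamma\subseteq A(\Kb)$ is finitely generated and $\dim X+\operatorname{rank}\Gamma<g$, then $X(\Kb)$ meets the division hull of the $p$-adic closure of $\Gamma$ in a finite set.
\item Suppose $A$ is the Jacobian of a curve with base point $b$, and let $\omega_0,\dots,\omega_n$ be independent regular differentials. For any $c_0,\dots,c_n\in\Kb$, the effective divisors $P_1+\dots+P_n$ over $\Kb$ with $\sum_j\int_b^{P_j}\omega_i=c_i$ for all $i$ lie in finitely many linear equivalence classes.
\end{enumerate}
\end{corollary}
\begin{proof}
The only abelian subvarieties are $0$ and $A$, so Remark \ref{remark.statement}(2) applies and gives (1). For (2), take for $W$ the span of $\log\Gamma$. For (3), take for $X$ the image of the $n$th symmetric power, and for $W$ the annihilator of the $\omega_i$.
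\end{proof}

For points over a fixed finite extension, Chabauty's method has been carried beyond curves by Siksek \cite{siksek}, by Dogra \cite{dogra}, who controls the unlikely intersections with Ax--Schanuel, and by Caro--Pasten \cite{caro-pasten}. Over $\Kb$, the results in the literature concern groups of finite rank, or their division hulls. These include the Mordell--Lang theorem \cite{faltings,mcquillan}, Coleman's work on the common zeros of all $g$ integrals on a curve \cite{coleman:torsion}, the recent bounds of Dogra--Pandit \cite{dogra-pandit} for curves and division hulls of unramified groups, and Serban's theorems for formal groups \cite{serban:mm,serban:ball}. The arguments there that control ramification use that Galois moves a division point by a torsion point. This fails in $\log^{-1}(W)$. We know of no published finiteness theorem over $\Kb$ for a general $W$, and we have not found the question posed in this generality.

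\subsection{A model computation}
The mechanism is easiest to see for torsion points of a torus; we will not use this example later. Let $X\subseteq\mbb{G}_m^g$ be defined over $\mbb{Q}_p$, and let $x=(\zeta^{a_1},\dots,\zeta^{a_g})\in X$ have order $p^n$. There are two lifts of $x$ to $\BdR$. One is $x$ itself, through $\overline{\mbb{Q}}_p\subset\BdR$, and it lies on $X$. The other is a Teichm\"uller lift $\tilde x$, which is integral. They are related by
\[ x=\tilde x\cdot\exp(-p^{-n}t\,a),\qquad a=(a_1,\dots,a_g), \]
where $t$ is Fontaine's period. Now restrict to a disc of radius about $|p|^n$ around the point $t=0$ of the Fargues--Fontaine curve. There $\tilde x$ is constant to high precision, while $p^{-n}t$ is essentially a coordinate. So $X$ very nearly contains a piece of a translated one-parameter subgroup. This is a Brody curve in the sense of \cite{brody}.

\subsection{The period of a point and the strategy of proof}
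To a point $x$ with $\lambda(x)=0$ we attach an integral lift $\tilde x$ and a period $s=\lambda(\tilde x)$. The lift comes from Fontaine's construction \cite{fontaine:pdiv}. The comparison of $\log\tilde x$ with the constant lift of $\log x$ to $\BdR$ is taken from Howe--Morrow--Wear \cite[\S6.2]{hmw}, who identify the first order term of the difference with the Fontaine integral of \cite{fontaine:integral,imz}. We need the higher order terms too.

A Frobenius equation bounds the number of zeros of $s$. Hence, if $s$ is large, it becomes a polynomial of bounded degree after rescaling to a small disc. This produces an approximate curve in $X$ whose image under $\lambda$ is algebraic, which Ax's theorem forbids away from $Z$. So $s$ is bounded.

Points with bounded period lie, up to unramified translation, in a fixed tube on which $\lambda$ is given by an element of a Noetherian ring. We finish by applying Ax's theorem again, to tuples of Frobenius conjugates. This last step combines Hrushovski's use of the Frobenius polynomial \cite{hrushovski} with the restriction of scalars idea of \cite{siksek,dogra}.

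\subsection{Outline}
We collect facts on arcs and period rings in \S\ref{s.prelim}, and draw the geometric consequences of Ax's theorem in \S\ref{s.anomalous}. The period is constructed in \S\ref{s.period} and bounded in \S\ref{s.brody}. Points with bounded period are located in \S\ref{s.tube}, and Theorem \ref{theorem.main} is proved in \S\ref{s.proof}. We end in \S\ref{s.questions} with what remains open.

\section{Preliminaries}\label{s.prelim}

This section fixes our conventions for the two tools we use, Ax's theorem and the rings of functions on the Fargues--Fontaine curve.

\subsection{Arcs}
An \textsf{arc} in a subvariety $X$ of an abelian variety over $\Kb$ consists of the following data: a differential field $(E,\partial)$ whose field of constants $\Omega\supseteq\Kb$ is algebraically closed, a point $x\in X(E)$, and an $E$-point $\ell$ of the Lie algebra such that $\partial\ell$ is the logarithmic derivative of $x$. A formal curve $\gamma\in X(\Omega[[w]])$ gives an arc with $\ell=\log(\gamma-\gamma(0))$. An ultraproduct of arcs is an arc. Recall that an abelian variety over $\Kb$ has countably many abelian subvarieties, and acquires no new ones over $\Omega$.

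\begin{theorem}[{Ax \cite{ax}; see \cite[Theorem 3.8]{kirby}}]\label{theorem.ax}
Let $(x,\ell)$ be an arc, and let $B$ be the smallest abelian subvariety such that $x$ lies in a translate of $B$ by an $\Omega$-point. Then $\ell$ lies in a translate of $\Lie B$ by an $\Omega$-point, and if $B\neq0$ then $\td_\Omega\Omega(x,\ell)\geq\dim B+1$.
\end{theorem}

\subsection{Period rings}\label{ss.rings}
Our reference is \cite[Chapters 1--2]{ff}. Let
\[\bA=W(\mc{O}_{C^\flat})\otimes_{W(\mbb{F}_q)}\mc{O}_K,\]
with its $q$-Frobenius $\varphi$. The kernel of $\theta\colon\bA\to\mc{O}_C$ is generated by $\xi=\pi-[\pi^\flat]$. The $\xi$-adic completion of $\bA[1/p]$ is $\BdR$, and it contains $\Kb$. We normalize $v$ on $C^\flat$ by $v(\pi^\flat)=1$. For $u>0$ there is a valuation
\[ w_u\Big(\sum_n[a_n]\pi^n\Big)=\min_n\,\big(n+u\,v(a_n)\big). \]
Let $B^+$ be the completion of $\bA[1/p]$ for all the $w_u$, and let $B_1$ be the completion of $\bA[1/p,1/[\pi^\flat]]$ for $w_1$. On vectors, $v$ and $w_u$ denote the minimum over the coordinates.

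For $0\neq f\in B^+$, the function $u\mapsto w_u(f)$ is concave, piecewise linear and non-decreasing, and $w_u(\varphi f)=w_{qu}(f)$. We use the factorization theorem of Fargues--Fontaine: if the slope of this function drops by $m$ at $u=1$, then
\begin{equation}\label{eq.factor}
 f=f_0\prod_{i=1}^m(\pi-[a_i]),\qquad f_0\in B_1^\times,\quad v(a_i)=1 .
\end{equation}

For an integer $\delta\geq2$, let $\bA_\delta$ be the $\pi$-adic completion of $\bA[T]/(\pi^\delta T-\xi)$. It plays the role of the ring of integral functions on the disc $|\xi|\leq|\pi|^\delta$. It has the following properties.
\begin{enumerate}
\item[(i)] Since $(\pi,\xi)$ is a regular sequence, $\bA_\delta$ is $\pi$-torsion free and $\bA_\delta/\pi^\delta=(\mc{O}_C/\pi^\delta)[T]$. Also $\bA_\delta/T=\mc{O}_C$, and $\bA_\delta/T^n$ injects into $\BdR/\Fil^n$.
\item[(ii)] For $\delta'<\delta$ there is a map $\bA_{\delta'}\to\bA_\delta$ with $T\mapsto\pi^{\delta-\delta'}T$. Modulo $\pi^{\delta-\delta'}$, it sends $f$ to the constant polynomial $\theta(f)$.
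\item[(iii)] The element $[\pi^\flat]/\pi=1-\pi T$ is a unit of $\bA_2$. Writing $[a]\pi^n=[a\pi^{\flat n}](\pi/[\pi^\flat])^n$, we obtain a continuous map $B_1\to\bA_2[1/p]$ that takes the elements with $w_1\geq0$ into $\bA_2$.
\end{enumerate}

Let $\hat A$ be the formal group of $A$, with coordinates $t=(t_1,\dots,t_g)$. The ring $\bA$ is local with residue field $k$, and $A(k)$ is a torsion group. So every point of $A(\bA)$ has a multiple in $\hat A(\bA)$, where the logarithm converges in $B^+$. This defines a homomorphism $\log\colon A(\bA)\to\Lie A\otimes B^+$, which commutes with $\varphi$.

\section{The anomalous locus}\label{s.anomalous}

Here we prove Theorem \ref{theorem.main}(1), along with two statements about arcs. The passage from Ax's theorem to uniform statements is a standard one; compare \cite{bmz,kirby}.

For an abelian subvariety $B$, let $Z_B$ be the set of $x\in X$ at which $X\cap(x+B)$ has dimension at least $\max(1,\rho(B))$. It is closed, by semicontinuity for $X\to A/B$, and its formation commutes with extension of the ground field. We have $Z=\bigcup_BZ_B$.

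\begin{lemma}\label{lemma.curve}
Let $(x,\ell)$ be an arc in $X$ with $x$ non-constant and $\td_\Omega\Omega(\lambda(\ell))\leq1$. Then $x\in Z_B(E)$ for some $B$.
\end{lemma}
\begin{proof}
Let $B$ be as in Theorem \ref{theorem.ax}, and let $Y$ be the Zariski closure of $x$ over $\Omega$. We have $\td_\Omega\Omega(\ell)\leq\dim B-\rho(B)+1$. So Ax's inequality gives $\dim Y\geq\rho(B)$. Also $\dim Y\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.main}(1)]
Consider the non-constant formal curves in $X$ over $\Kb$ for which $\lambda(\ell)$ lies in a line. We claim that one finite union $Z'$ of the $Z_B$ contains them all. If not, enumerate the $B$, and choose for each $n$ such a curve that lies in none of the first $n$ sets $Z_B$. A non-principal ultraproduct of these arcs contradicts Lemma \ref{lemma.curve}.

Now let $Y\subseteq a+B$ be anomalous, and let $y$ be a smooth point of $Y$. Near $y$, the map $\lambda$ takes values in an affine space of dimension $\rho(B)\leq\dim Y$. So the preimage of a line through $\lambda(y)$ contains a non-constant formal curve through $y$. Thus $y\in Z'$. It follows that $Z=Z'$.
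\end{proof}

Let $B_0$ be the largest abelian subvariety with $\rho(B_0)=0$, and let $\pr\colon A\to A'=A/B_0$ be the quotient. Then $\lambda$ factors through $A'$, and $\rho(B)\geq1$ for every non-zero $B\subseteq A'$. By a \textsf{relation} we mean a homomorphism $A^N\to A'$ of the form
\[ (x_1,\dots,x_N)\longmapsto n\,\pr(x_i)-\sum_{j<i}\psi_j\,\pr(x_j),\qquad n\geq1,\ \psi_j\in\End(A'_{\Kb}). \]

\begin{lemma}\label{lemma.relations}
For every $N\geq1$ there is a finite set $\mc{R}$ of relations with the following property. Let $(x,\ell)$ be an arc in $(X\smallsetminus Z)^N$ such that $(\lambda(\ell_i))_i$ lies in an affine subspace of $\fq_\Omega^N$ of dimension at most $N$. Then some member of $\mc{R}$ is constant on $x$.
\end{lemma}
\begin{proof}
There are countably many relations, and $Z$ is closed. So, by taking an ultraproduct of counterexamples, it is enough to find some constant relation for each single arc.

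Let $B\subseteq A'^N$ be the subgroup attached by Theorem \ref{theorem.ax} to $\pr(x)$. Let $B_{\leq i}$ be its projection to the first $i$ factors, and let $B_i\subseteq A'$ be the identity component of $\ker(B_{\leq i}\to B_{\leq i-1})$. Write $\nu$ for the number of $i$ with $B_i\neq0$.

Over the algebraic closure of $\Omega(x_1,\dots,x_{i-1})$, the Zariski closure of $x_i$ lies in a translate of $\pr^{-1}(B_i)$. It does not lie in $Z$. So its dimension is $0$ if $B_i=0$, and is at most $\rho(B_i)-1$ otherwise. Hence
\[ \td_\Omega\Omega(x)\leq\sum_i\rho(B_i)-\nu .\]
The rank of $\lambda^N$ on $\Lie B$ is at least $\sum_i\rho(B_i)$. Therefore
\[ \td_\Omega\Omega(\pr(\ell))\leq\dim B-\sum_i\rho(B_i)+N .\]
If $B\neq0$, Ax's inequality now gives $\nu<N$. If $B=0$, then $\nu=0$. In both cases some $B_i$ is zero, so $B_{\leq i}\to B_{\leq i-1}$ is an isogeny. By Poincar\'e reducibility, a multiple of the $i$th coordinate on $B$ is then an $\End(A'_{\Kb})$-linear combination of the earlier ones. This is the required relation.
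\end{proof}

From now on we enlarge $K$ so that $X$, $W$, $Z$, $B_0$ and all endomorphisms of $A'$ are defined over $K$. We write $\fq$ also for its $K$-form, and we fix a basis of it.

\section{The period of a point}\label{s.period}

We now define the period, and describe its restriction to small discs. Let $F$ be the Frobenius endomorphism of the special fibre of $A$. Its characteristic polynomial $\chi\in\mbb{Z}[T]$ is monic of degree $2g$, with $\chi(0)=q^g$ and $\chi(F)=0$.

Let $x\in A(\Kb)$. Choose a compatible system $x^{(n)}$ of $p^n$-division points of $x$, and lift each to $\hat x^{(n)}\in A(\bA)$. The difference $p\hat x^{(n+1)}-\hat x^{(n)}$ is a point of $\hat A$ with coordinates in $\xi\bA$. So the limit
\[ \tilde x=\lim_n p^n\hat x^{(n)}\in A(\bA) \]
exists in the $(\pi,\xi)$-adic topology, and $\theta(\tilde x)=x$.

\begin{definition}
A \textsf{period} of $x$ is an element $s=\lambda(\tilde x)\in\fq\otimes_KB^+$ obtained in this way.
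\end{definition}

\begin{lemma}\label{lemma.period}
We have $\chi(\varphi)s=0$. Suppose moreover that $\lambda(x)=0$. View $x$ as a $\BdR$-point through $\Kb\subset\BdR$, and let $y\in\Lie A\otimes\Fil^1\BdR$ be the formal logarithm of $x-\tilde x$. Then $\lambda(y)=-s$. In particular $\theta(s)=0$.
\end{lemma}
\begin{proof}
On $A(\bA/\pi)$ the map $\varphi$ acts as $F$. So $\chi(\varphi)\hat x^{(n)}$ is a point of $\hat A$ with coordinates in $\pi\bA$. Multiplying by $p^n$ and passing to the limit gives $\chi(\varphi)\tilde x=0$, whence the first claim.

The logarithm is a homomorphism on points with values in the Banach algebra $\BdR/\Fil^n$, and it is functorial for continuous maps of $K$-algebras. Hence $y=\log x-\log\tilde x$. Apply $\lambda$.
\end{proof}

Put $d=2v(q^g)$.

\begin{lemma}\label{lemma.normal-form}
Let $0\neq f\in B^+$ satisfy $\chi(\varphi)f=0$ and $\theta(f)=0$. There are real numbers $\mu(\delta)$, for $\delta\geq3$, such that
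\[ 1\leq\mu(\delta+1)-\mu(\delta)\leq d,\qquad \mu(\delta)\leq w_1(f)+d\delta, \]
and such that $f=[c]f_\delta$ in $\bA_\delta[1/p]$. Here $c\in C^\flat$ has valuation $\mu(\delta)$, and $f_\delta\in\bA_\delta$ reduces modulo $\pi^{\delta-2}$ to a polynomial in $T$ of degree at most $d$ with a unit coefficient.
\end{lemma}
\begin{proof}
The equation expresses $q^gf$ as an integral combination of the $\varphi^jf$ with $j\geq1$. Since $w_u(f)$ is non-decreasing in $u$, this gives
\[ w_1(f)-w_{1/q}(f)\leq v(q^g). \]
By concavity, the slope to the left of $u=1$ is at most $v(q^g)/(1-1/q)\leq d$. The slope to the right is non-negative. So $m\leq d$ in \eqref{eq.factor}.

By \S\ref{ss.rings}(iii), $f_0$ is the product of a Teichm\"uller element of valuation $w_1(f_0)$ and a unit of $\bA_2$. By \S\ref{ss.rings}(ii), that unit is constant modulo $\pi^{\delta-2}$.

Write each remaining factor as $\pi-[a_i]=[\beta_i]+b_i\xi$, with $\beta_i$ in the maximal ideal of $\mc{O}_{C^\flat}$ and $b_i\in\bA$. Mapping to $W(k)\otimes_{W(\mbb{F}_q)}\mc{O}_K$ shows that $b_i$ is a unit. In $\bA_\delta$ the factor is $[\beta_i]+b_i\pi^\delta T$. Choose $c_i$ with $v(c_i)=\min(v(\beta_i),\delta)$. The factor is then $[c_i]$ times an element of $\bA_\delta$ whose reduction modulo $\pi^{\delta-2}$ has degree at most one and a unit coefficient. We can therefore take
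\[ \mu(\delta)=w_1(f_0)+\sum_{i=1}^m\min(v(\beta_i),\delta). \]
Some $\beta_i$ is zero because $\theta(f)=0$, and $w_1(f)=w_1(f_0)+m$. The inequalities follow.
\end{proof}

\section{Reparametrization}\label{s.brody}

The goal of this section is the following bound, which is the heart of the paper.

\begin{proposition}\label{prop.bounded}
For every $\varepsilon>0$ there is a constant $c_1$ with the following property. If $x\in X(\Kb)$ satisfies $\lambda(x)=0$ and $\dist(x,Z)\geq\varepsilon$, then every period of $x$ has $w_1(s)\geq-c_1$.
\end{proposition}

We first write down equations for the local images of $X$ under $\lambda$. Let $R$ be the $\pi$-adic completion of the ring of an affine open of $A$, and let $\mc{U}$ be the Berkovich spectrum of $R[1/p]$. For a rational domain $U=\{|f_i|\leq|f_0|\}$ in $\mc{U}$, with $f_i\in R$, write $R_U$ for the image of $R\langle f_i/f_0\rangle$ in $\mc{O}(U)$. Let $Y$ denote the coordinates on $\fq$.

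\begin{lemma}\label{lemma.equations}
Every point of $\mc{U}$ at distance at least $\varepsilon$ from $Z$ has a rational neighbourhood $U$ for which there are integers $n,e,\kappa\geq1$ and series $G_1,\dots,G_l\in R_U\langle Y/\pi^e\rangle$ as follows.
\begin{enumerate}
\item The functions $G_i(a,\lambda(y))$ vanish on the affinoid space
\[ \mc{Z}=\{(a,y)\in U\times\Lie A:\ v(y)\geq n,\ v(\lambda(y))\geq e,\ a+\exp y\in X\}. \]
\item Let $a\in U(C)$. Let $P\in\fq\otimes_K C[T]$ have degree at most $d$, constant term zero, and Gauss valuation in $[e,e+d]$. Then some $G_i(a,P(T))$ has Gauss valuation at most $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the given point $a_0$. Choose $n_0$ so large that $|\pi|^{n_0}<\varepsilon$ and that $\exp$ is an integral isometry on $\{v(y)\geq n_0\}$. We only consider $a$ in the open set $\{\dist(a,Z)>|\pi|^{n_0}\}$. For such $a$, and $v(y)\geq n_0$, the point $a+\exp y$ is not in $Z$.

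The locus $\{y: v(y)\geq n_0,\ \lambda(y)=0,\ a_0+\exp y\in X\}$ is finite. Otherwise it would contain a non-constant formal curve over the completed algebraic closure of the residue field of $a_0$, against Lemma \ref{lemma.curve}. Pick $n\geq n_0$ such that $v(y)\neq n$ on this locus.

The set of $(a,y)\in\mc{U}\times\Lie A$ with $v(y)=n$ and $a+\exp y\in X$ is compact. Its image under $(a,y)\mapsto(a,\lambda(y))$ misses $(a_0,0)$. So this image misses $U\times\{v(Y)\geq e\}$, for some rational neighbourhood $U$ and some $e$. The coordinates of $y/\pi^n$ then have spectral norm less than one on $\mc{Z}$. Consequently
\[ \mc{Z}\longrightarrow U\times\{v(Y)\geq e\} \]
is a finite morphism \cite[\S6.3.2]{bgr}. Take for the $G_i$ generators of the kernel of the corresponding ring map, scaled to be integral. They satisfy (1), and their common zero set is the image of $\mc{Z}$.

Suppose that all the $G_i(a,P(T))$ vanish for some pair $(a,P)$ as in (2). Pulling $\mc{Z}$ back along $T\mapsto(a,P(T))$ gives a finite surjective cover of the unit disc. Since $P$ is not constant, this yields a non-constant formal curve in $X\smallsetminus Z$ whose image under $\lambda$ lies in a translate of the algebraic curve parametrized by $P$. That contradicts Lemma \ref{lemma.curve}.

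The pairs $(a,P)$ are the points of finitely many affinoids. We have shown that on each of them the coefficients of the $G_i(a,P(T))$ have no common zero. So these coefficients generate the unit ideal, which gives (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.bounded}]
By compactness, finitely many of the domains $U$ of Lemma \ref{lemma.equations}, in finitely many affine opens, cover all points at distance at least $\varepsilon$ from $Z$. So we may fix $U$ and assume that $x\in U$. We may also assume that $s\neq0$.

The lift $\tilde x$ is a homomorphism $R\to\bA$. We claim that it extends to $R_U\to\bA_{\delta_0}$, for some $\delta_0\geq2$ depending only on $U$. Choose $r$ with $\pi^r\in(f_0,f_1,\dots)$. Then $v(f_0(x))\leq r$, so $hf_0(\tilde x)\in\pi^r+\xi\bA$ for some $h\in\bA$. Hence $f_0(\tilde x)$ divides $\pi^r$, and so $\xi$, in $\bA_{\delta_0}$ whenever $\delta_0>r$. Also $f_i(\tilde x)\in f_0(\tilde x)\bA+\xi\bA$, because $|f_i(x)|\leq|f_0(x)|$. The claim follows.

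Apply Lemma \ref{lemma.normal-form} to the non-zero coordinates of $s$, and let $\mu(\delta)$ now denote the minimum of the resulting functions. Its increments still lie in $[1,d]$. Let $\delta>\delta_0$ be the least integer with $\mu(\delta)\geq e$. Then $w_1(s)\geq e-d\delta$, so it is enough to bound $\delta$. We may assume that $\delta>\delta_0+d+1$. By minimality, $\mu(\delta)<e+d$.

We have $s\in\pi^e\bA_\delta$, and
\[ -s\equiv P(T)\pmod{\pi^{e+\delta-\delta_0}} \]
for a polynomial $P$ of degree at most $d$ and Gauss valuation $\mu(\delta)$. Since $\theta(s)=0$, we can take $P(0)=0$. Thus $P$ is as in Lemma \ref{lemma.equations}(2).

Consider the elements $G_i(\tilde x,-s)\in\bA_\delta$. Let $y$ be as in Lemma \ref{lemma.period}. For each $m$, the pair $(\tilde x,y)$ is a point of $\mc{Z}$ with values in $\BdR/\Fil^m$. Indeed $y$ is nilpotent there, and $\tilde x+\exp y=x$ lies on $X$. As $\lambda(y)=-s$, the element $G_i(\tilde x,-s)$ vanishes in $\BdR/\Fil^m$. By \S\ref{ss.rings}(i) it is divisible by every power of $T$. So its image in the polynomial ring $(\mc{O}_C/\pi^{\delta-\delta_0})[T]$ is zero.

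By \S\ref{ss.rings}(ii), that image is $G_i(x,P(T))$. Lemma \ref{lemma.equations}(2) now gives $\delta-\delta_0\leq\kappa$.
\end{proof}

\section{Points with bounded period}\label{s.tube}

A point with bounded period need not stay away from the boundary of its residue disc. We show in this section that it can only approach the boundary along one formal subgroup of the special fibre.

Call a power series \textsf{bounded} if it lies in $\mc{O}_K[[t]][1/p]$. Suppose that $f\in K[[t]]$ has bounded differential. Then the $I$th divided derivative of $f$ has denominator $O(|I|)$. Taylor's formula shows that
\begin{equation}\label{eq.taylor}
 f(z)-f(z')\text{ has uniformly bounded denominator when }z\equiv z'\bmod\pi .
\end{equation}

Let $G$ be the reduction of $\hat A$, and let $K_0=W(\mbb{F}_q)[1/p]$. A \textsf{quasi-logarithm} of $G$ is a series $f$ with $f(0)=0$ and bounded differential such that $f(t+_Gt')-f(t)-f(t')$ is bounded. By \eqref{eq.taylor}, we may compute $t+_Gt'$ with any lift of the group law, for instance one with coefficients in $W(\mbb{F}_q)$. The quasi-logarithms with coefficients in $K_0$, taken modulo bounded series, form the contravariant Dieudonn\'e isocrystal $D(G)$. Its Frobenius is $f\mapsto f^\sigma(t^p)$, where $\sigma$ acts on the coefficients by the Frobenius of $K_0$ \cite[\S5]{katz}.

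The coordinates $\lambda_j$ of $\lambda$ on $\hat A$ are quasi-logarithms. Write
\[ \lambda_j=\sum_{0\leq i<[K:K_0]}\pi^if_{ij},\qquad f_{ij}\in K_0[[t]]. \]
The $f_{ij}$ are quasi-logarithms too. The sub-isocrystal of $D(G)$ that they generate is $h^*D(H)$, for a surjection $h\colon G\to H$ of $p$-divisible formal groups over $\mbb{F}_q$. We lift $h$ to a tuple $(h_i)$ of series over $W(\mbb{F}_q)$ without constant term. For $M\geq1$, put
\[ \Delta_M=\{z\in\hat A(\mc{O}_C):v(h(z))\geq1/M\},\qquad R_M=\mc{O}_K\langle z_i\rangle[[t]]/(h_i^M-\pi z_i). \]
Thus $\Delta_M$ is the set of $\mc{O}_C$-points of the Noetherian ring $R_M$.

\begin{lemma}\label{lemma.tube}
The set $\Delta_M$ is a Galois stable subgroup that contains all points congruent to $0$ modulo $\pi$. The restriction of $\lambda$ to $\Delta_M$ is given by an element of $\fq\otimes_KR_M[1/p]$.
\end{lemma}
\begin{proof}
The set is the kernel of $\hat A(\mc{O}_C)\to H(\mc{O}_C/\pi^{1/M})$. Each $\lambda_j$ is the sum of a bounded series and a series $f\circ h$, where $f$ is a quasi-logarithm of $H$. The coefficient of $h^I$ in $f\circ h$ has denominator $O(|I|)$, while $h^I$ is divisible in $R_M$ by a power of $\pi$ whose exponent grows linearly with $|I|$. So $f\circ h$ converges in $R_M[1/p]$.
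\end{proof}

\begin{proposition}\label{prop.tube}
For every $c_1$ there is an $M$ such that each $x\in A(\Kb)$ having a period with $w_1(s)\geq-c_1$ lies in $A(\mc{O}_{K^\ur})+\Delta_M$.
\end{proposition}
\begin{proof}
All bounds in this proof are independent of $x$. Choose $a\in A(\mc{O}_{K^\ur})$ with the same reduction as $x$. Let $x^\flat\in G(\mc{O}_{C^\flat})$ be the reduction of $\tilde x-a$ modulo $\pi$, and let $[x^\flat]$ be its coordinatewise Teichm\"uller lift. By \eqref{eq.taylor},
\[ s-\lambda(a)-\lambda([x^\flat])\in\fq\otimes_K\bA[1/p] \]
has bounded denominator. We have $w_u(s)\geq-c_1$ for all $u\geq1$, and $w_u(\lambda([x^\flat]))\to\infty$ as $u\to\infty$. So the constant $\lambda(a)$ is bounded. Hence $w_1(\lambda([x^\flat]))$ is bounded below.

The ring $\bA$ is free over $W(\mc{O}_{C^\flat})$ on the powers $\pi^i$, and $w_1$ differs by a bounded amount from the minimum of the values of $w_1$ on the coordinates. So each $w_1(f_{ij}([x^\flat]))$ is bounded below. The $p$-Frobenius does not decrease $w_1$, and it takes $f([x^\flat])$ to $f^\sigma([x^\flat]^p)$. Therefore $w_1(f([x^\flat]))$ is bounded below for each fixed $f$ whose class lies in $h^*D(H)$.

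Let $\mc{H}$ be a lift of $H$ to a formal group over $W(\mbb{F}_q)$, and put $z=h(x^\flat)\in H(\mc{O}_{C^\flat})$. Applying the last statement to $\log_{\mc{H}}\circ\,h$, and using \eqref{eq.taylor}, we find that $w_1(\log_{\mc{H}}[z])$ is bounded below. We claim that this bounds $v(z)$ away from zero, and we may assume $v(z)<1$.

On $H$, multiplication by $p$ has no linear term and divides a power of Frobenius. So there is a constant $b$ with $2v(z')\leq v(pz')\leq b\,v(z')$ for all $z'\in H(\mc{O}_{C^\flat})$. Let $n$ be the least integer with $v(p^nz)\geq1$. Then $v(p^nz)\leq b$. The point $p^n[z]\in\mc{H}(\bA)$ lifts $p^nz$, so it has $w_1\geq1$. For a fixed $m$, the point $p^{n+m}[z]$ therefore lies in the region where $\log_{\mc{H}}$ preserves $w_1$. Hence
\[ (n+m)v(p)+w_1(\log_{\mc{H}}[z])=w_1(p^{n+m}[z])\leq v(p^{n+m}z)\leq b^{m+1}. \]
This bounds $n$, and $v(z)\geq b^{-n}$. The claim is proved.

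Finally, $h(x-a)$ and $z$ agree under $\mc{O}_C/\pi=\mc{O}_{C^\flat}/\pi^\flat$. So $v(h(x-a))\geq\min(1,v(z))$.
\end{proof}

\section{Proof of the finiteness theorem}\label{s.proof}

It remains to prove Theorem \ref{theorem.main}(2). We use the following way of extracting formal curves from infinite sets of points.

\begin{lemma}\label{lemma.extract}
Let $S$ be a quotient of a ring $\mc{O}_K\langle z_1,\dots,z_r\rangle[[t_1,\dots,t_m]]$, and let $\Sigma$ be an infinite set of continuous $\mc{O}_{\Kb}$-points of $S$. Let $\phi_1,\dots,\phi_l$ be morphisms from $\Spec S[1/p]$ to $K$-varieties, each with finite fibres on $\Sigma$. Then there is a formal curve $S\to\Kb[[w]]$, centred at a point of $\Sigma$, which lies in the Zariski closure of $\Sigma$ and on which no $\phi_i$ is constant.
\end{lemma}
\begin{proof}
The ring $S$ is Noetherian and excellent \cite{valabrega}. So some irreducible component $\Spec S'$ of the closure of $\Sigma$ in $\Spec S[1/p]$ contains an infinite dense subset of $\Sigma$, and it is regular at one of these points. Completing there embeds $S'$ in a ring $\Kb[[w_1,\dots,w_n]]$. No $\phi_i$ factors through a closed point on $\Spec S'$, so none is constant on this formal germ. A general line in the germ has the same property.
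\end{proof}

Since $\lambda$ is surjective, we may translate $X$ and enlarge $K$ to arrange that $c=0$. We may assume $\fq\neq0$, as otherwise $X\smallsetminus Z$ is finite. Let $\Sigma$ be the set in the theorem. By Propositions \ref{prop.bounded} and \ref{prop.tube}, there is an $M$ with
\[ \Sigma\subseteq A(\mc{O}_{K^\ur})+\Delta_M . \]

\begin{lemma}\label{lemma.discs}
The reductions of the points $\pr(x)$, for $x\in\Sigma$, form a finite subset of $A'(k)$.
\end{lemma}
\begin{proof}
Take $N=2g\dim\fq$, and let $\mc{R}$ be the finite set of Lemma \ref{lemma.relations}. Write $F$ also for the Frobenius of the special fibre $A'_k$. Its complex eigenvalues have absolute value $\sqrt q$, so $F^{-m}\to0$ in $\End(A'_k)\otimes\mbb{R}$. We can therefore choose $0\leq m_1<\dots<m_N$, with large gaps, so that
\begin{equation}\label{eq.isogeny}
 nF^{m_i}-\sum_{j<i}\psi_jF^{m_j}
\end{equation}
is an isogeny of $A'_k$ for every relation in $\mc{R}$. Write $T^{m_i}\equiv\sum_{j<2g}a_{ij}T^j$ modulo $\chi$, with $a_{ij}\in\mbb{Z}$.

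Let $\tau\in\Gal(\Kb/K)$ lift the $q$-Frobenius. For $x\in\Sigma$, put
\[ y_i=\tau^{m_i}x-\sum_{j<2g}a_{ij}\tau^jx\qquad(1\leq i\leq N). \]
Then $\lambda(y_i)=0$. Moreover $y_i\in\Delta_M$. This is because $\chi(\tau)$ takes unramified points to points congruent to $0$ modulo $\pi$, and $\Delta_M$ is a Galois stable subgroup containing those.

Suppose that the lemma is false. Choose infinitely many $x\in\Sigma$ for which the $\pr(x)$ have distinct reductions. Passing to an infinite subset, we may assume that for each $j<2g$ the points $\tau^jx$ reduce into one affine open of $A$. Let $S$ be the completed tensor product of the rings of these $2g$ opens with $N$ copies of $R_M$. It carries tautological points $\mathbf{z}_j,\mathbf{y}_i\in A(S)$, and we set
\[ \mathbf{x}_i=\mathbf{y}_i+\sum_{j<2g}a_{ij}\mathbf{z}_j . \]
Each of our points $x$ defines a point $((\tau^jx)_j,(y_i)_i)$ of $S$, at which $\mathbf{x}_i=\tau^{m_i}x\in X\smallsetminus Z$. The conditions $\mathbf{x}_i\in X$ and $\lambda(\mathbf{y}_i)=0$ are Zariski closed in $\Spec S[1/p]$, the second by Lemma \ref{lemma.tube}.

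Evaluate a member of $\mc{R}$ on $(\mathbf{x}_1,\dots,\mathbf{x}_N)$ at the point defined by $x$, and reduce to $k$. The result is the image of the reduction of $\pr(x)$ under the isogeny \eqref{eq.isogeny}. So each member of $\mc{R}$ has finite fibres on our set of points.

Lemma \ref{lemma.extract} now gives an arc in $(X\smallsetminus Z)^N$ on which no member of $\mc{R}$ is constant. Along this arc $\lambda(\mathbf{y}_i)=0$. Hence $(\lambda(\mathbf{x}_i))_i$ lies in a translate of the image of the linear map $\fq^{2g}\to\fq^N$ with matrix $(a_{ij})$. That image has dimension at most $N$, contradicting Lemma \ref{lemma.relations}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.main}(2)]
Suppose that $\Sigma$ is infinite. Let $\mc{B}$ be the abelian scheme with generic fibre $B_0$. Since $A$ is isogenous to $\mc{B}\times A'$, the image of $\mc{B}(k)$ has finite index in the kernel of $A(k)\to A'(k)$. By Lemma \ref{lemma.discs}, there is an $a_0\in A(\mc{O}_{K^\ur})$ such that infinitely many $x\in\Sigma$ reduce into the translate of that image by the reduction of $a_0$. Each such $x$ can be written
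\[ x=a_0+b+y,\qquad b\in\mc{B}(\mc{O}_{K^\ur}),\quad y\in\Delta_M, \]
and then $\lambda(y)=-\lambda(a_0)$.

Let $K'/K$ be a finite unramified extension over which $a_0$ is defined. Infinitely many of the points $b$ reduce into one affine open of $\mc{B}$. Let $S$ be the completed tensor product of the ring of that open with $R_M$ and $\mc{O}_{K'}$. Apply Lemma \ref{lemma.extract}, over $K'$, to the points $(b,y)$ and the morphism $(b,y)\mapsto a_0+b+y$. We obtain a non-constant formal curve in $X$, centred at a point outside $Z$, along which $\lambda$ is constant. This contradicts Lemma \ref{lemma.curve}.
\end{proof}

\section{Near the anomalous locus}\label{s.questions}

The constant $\varepsilon$ enters only through Lemma \ref{lemma.equations}. The arguments of \S\ref{s.tube} and \S\ref{s.proof} apply to any set of solutions outside $Z$ whose periods are bounded. So a sequence of distinct solutions in $X\smallsetminus Z$ must converge to $Z$, and its periods must tend to infinity. We have not been able to rule out such sequences.

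\begin{question}
Is $\{x\in(X\smallsetminus Z)(\Kb):\lambda(x)=c\}$ always finite? For $W=0$ the anomalous subvarieties are the translates of non-zero abelian subvarieties contained in $X$, and the answer is yes by \cite{raynaud}. One can also ask whether Theorem \ref{theorem.main} holds when $A$ has bad reduction, or when $X$ and $W$ are defined only over $C$. Our proof uses good reduction to construct the period, and it uses algebraicity for the constant lift of $x$ to $\BdR$.
\end{question}

\begin{thebibliography}{99}

\bibitem{ax} J.~Ax. Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups. \emph{Amer. J. Math.}, 94:1195--1204, 1972.

\bibitem{bmz} E.~Bombieri, D.~Masser, and U.~Zannier. Anomalous subvarieties: structure theorems and applications. \emph{Int. Math. Res. Not.}, 2007.

\bibitem{bgr} S.~Bosch, U.~G\"untzer, and R.~Remmert. \emph{Non-Archimedean analysis}. Springer, 1984.

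\bibitem{brody} R.~Brody. Compact manifolds and hyperbolicity. \emph{Trans. Amer. Math. Soc.}, 235:213--219, 1978.

\bibitem{caro-pasten} J.~Caro and H.~Pasten. A Chabauty--Coleman bound for surfaces. \emph{Invent. Math.}, 234, 2023.

\bibitem{chabauty} C.~Chabauty. Sur les points rationnels des courbes alg\'ebriques de genre sup\'erieur \`a l'unit\'e. \emph{C. R. Acad. Sci. Paris}, 212:882--885, 1941.

\bibitem{coleman:chabauty} R.~F. Coleman. Effective Chabauty. \emph{Duke Math. J.}, 52:765--770, 1985.

\bibitem{coleman:torsion} R.~F. Coleman. Torsion points on curves and $p$-adic abelian integrals. \emph{Ann. of Math. (2)}, 121:111--168, 1985.

\bibitem{dogra} N.~Dogra. Unlikely intersections and the Chabauty--Kim method over number fields. \emph{Math. Ann.}, 389, 2024.

\bibitem{dogra-pandit} N.~Dogra and S.~Pandit. A Buium--Coleman bound for the Mordell--Lang conjecture. arXiv:2504.10155.

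\bibitem{faltings} G.~Faltings. The general case of S.~Lang's conjecture. In \emph{Barsotti Symposium in Algebraic Geometry}, pages 175--182. Academic Press, 1994.

\bibitem{ff} L.~Fargues and J.-M. Fontaine. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique. \emph{Ast\'erisque}, 406, 2018.

\bibitem{fontaine:pdiv} J.-M. Fontaine. Groupes $p$-divisibles sur les corps locaux. \emph{Ast\'erisque}, 47--48, 1977.

\bibitem{fontaine:integral} J.-M. Fontaine. Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux. \emph{Invent. Math.}, 65:379--409, 1982.

\bibitem{hmw} S.~Howe, J.~S. Morrow, and P.~Wear. The conjugate uniformization via 1-motives. arXiv preprint, 2022.

\bibitem{hrushovski} E.~Hrushovski. The Manin--Mumford conjecture and the model theory of difference fields. \emph{Ann. Pure Appl. Logic}, 112:43--115, 2001.

\bibitem{imz} A.~Iovita, J.~S. Morrow, and A.~Zaharescu. On $p$-adic uniformization of abelian varieties with good reduction. \emph{Compos. Math.}, 158, 2022.

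\bibitem{katz} N.~M. Katz. Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums. In \emph{Automorphic forms, representation theory and arithmetic (Bombay, 1979)}, pages 165--246. Springer, 1981.

\bibitem{kirby} J.~Kirby. The theory of the exponential differential equations of semiabelian varieties. \emph{Selecta Math. (N.S.)}, 15:445--486, 2009.

\bibitem{mcquillan} M.~McQuillan. Division points on semi-abelian varieties. \emph{Invent. Math.}, 120:143--159, 1995.

\bibitem{raynaud} M.~Raynaud. Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion. In \emph{Arithmetic and geometry, Vol.~I}, pages 327--352. Birkh\"auser, 1983.

\bibitem{serban:mm} V.~Serban. On $p$-adic versions of the Manin--Mumford conjecture. \emph{Int. Math. Res. Not.}, rnab136, 2021.

\bibitem{serban:ball} V.~Serban. Unlikely intersections on the $p$-adic formal ball. arXiv:2107.06610.

\bibitem{siksek} S.~Siksek. Explicit Chabauty over number fields. \emph{Algebra Number Theory}, 7:765--793, 2013.

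\bibitem{valabrega} P.~Valabrega. A few theorems on completion of excellent rings. \emph{Nagoya Math. J.}, 61:127--133, 1976.

\end{thebibliography}

\end{document}
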